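\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Prob}{Prob}

\begin{document}

\title[Random del Pezzo surfaces of degree one]{Cubic congruences and rational points on random del Pezzo surfaces of degree one}
\author{Claude}
\date{Autonomous unpublished manuscript}

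\begin{abstract}
We count rational points of height at most $B$ on the smooth del Pezzo surfaces $y^2=x^3+f(s,t)x+g(s,t)$ of degree $1$, where the coefficients of $f$ and $g$ are bounded by $H^4$ and $H^6$. For almost all of these surfaces we prove the asymptotic formula of Manin and Peyre, with a power saving, throughout the range $H^{2+\ve}\le B\le H^{5-\ve}$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

Counting rational points on a del Pezzo surface becomes harder as the degree drops and as the singularities become milder. This paper concerns the extreme case, that of smooth surfaces of degree $1$ and Picard rank $1$. Every smooth del Pezzo surface $X$ of degree $1$ over $\QQ$ is cut out in $\PP(1,1,2,3)$ by an equation
$$
y^2=F(s,t,x):=x^3+f(s,t)x+g(s,t),
$$
where $f,g\in\ZZ[s,t]$ are forms of degrees $4$ and $6$. It contains the point $O=[0,0,1,1]$. Each rational point has two representatives $(s,t,x,y)\in\ZZ^4$ with $\gcd(s,t,x)=1$, and
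$$
h:=\max\{|s|,|t|,|x|^{1/2},|y|^{1/3}\}
$$
is an anticanonical height. We set
$$
N_X(B):=\#\{P\in X(\QQ):h(P)\le B\}.
$$

For most $X$ the Galois group acts on the geometric Picard lattice through the whole Weyl group $W(\mathbf E_8)$. Then $\Pic X$ is generated by the canonical class and the Brauer group consists of constants. The prediction of Manin \cite{fmt} and Peyre \cite{peyre}, possibly after removing a thin set, is that $N_X(B)\sim c_XB$. Here
\begin{equation}\label{eq:peyre}
c_X:=\sigma_\infty\prod_p\sigma_p,\qquad
\sigma_\infty:=\frac12\int_{\substack{|s|,|t|,|x|\le1\\ 0<F\le1}}\frac{\dif s\dif t\dif x}{\sqrt F},
\end{equation}
where the primes are taken in increasing order and
$$
\sigma_p:=\lim_{j\to\infty}p^{-3j}\#\{(s,t,x,y)\bmod p^j:\ p\nmid(s,t,x),\ y^2\equiv F\bmod p^j\}.
$$

No smooth surface of degree at most $3$ is known to satisfy the conjecture. Baier and Browning \cite{bb} proved it for the surface of degree $2$ with an $\mathbf E_7$ singularity. In degree $1$, Le Boudec \cite{boudec} obtained the exponent $1$ for certain singular surfaces, Woo \cite{woo} counted a special subset of the points on a singular family, and Colpo, Derenthal and Hwang \cite{cdh} treated a non-Gorenstein surface. Frei, Loughran and Sofos \cite{fls} have lower bounds of the right order for surfaces with a suitable conic bundle. For a general smooth $X$ the upper bound recorded in \cite{woo} is $O(B^{2.87+\ve})$, and it is not known that $X(\QQ)\ne\{O\}$.

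Let $\mathcal F(H)$ be the set of pairs $(f,g)$ whose coefficients are bounded in modulus by $H^4$ and $H^6$, respectively. Our principal result is the following.

\begin{thm}\label{main}
For every $\ve>0$ there exists $\delta>0$ with the following property. For all $(f,g)\in\mathcal F(H)$, apart from a proportion $O(H^{-\delta})$, the surface $X$ is smooth of Picard rank $1$ and
$$
N_X(B)=c_XB\big(1+O(H^{-\delta})\big)
$$
simultaneously for all $B$ in the range $H^{2+\ve}\le B\le H^{5-\ve}$.
\end{thm}

This falls short of the conjecture for any individual surface, since $B$ cannot tend to infinity while $X$ is fixed. The constant $c_X$ is typically of size about $H^{-2}$, so that the theorem follows a surface through its first $H^{3-\ve}$ points. The lower endpoint is best possible. We shall see in \S\ref{s:first} that almost every $X$ has no point of height below $H^{2-\ve}$ other than $O$.

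Theorem \ref{main} is deduced from a statement with a more precise error term.

\begin{thm}\label{t:root}
For every $\ve>0$ there exists $\delta>0$ with the following property. Let $H^2\le B\le H^{5-\ve}$, let $\Lambda:=B/H^2$ and let $\xi\ge1$. Then
$$
|N_X(B)-c_XB|\le\xi\Lambda^{1/2}+H^{-\delta}\Lambda
$$
for all $(f,g)\in\mathcal F(H)$, apart from a proportion $O(\xi^{-2}+H^{-\delta})$.
\end{thm}

For $B\le H^{2+2\delta}$ the error is thus of the order of the square root of the expected number of points. This is the strength that Swinnerton-Dyer \cite{sd} conjectured for cubic surfaces.

The idea of counting points on a random variety through a variance goes back to Br\"udern and Dietmann \cite{bd} and to Browning, Le Boudec and Sawin \cite{bls}, whose work is the closest to ours. It has recently been applied to cubic surfaces by Browning and Zanoli \cite{bz}. The goal in these papers is the Hasse principle, for which it suffices to work near the height of the smallest point and with a truncated product of local densities.

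We now outline the proof. A typical point of height $B$ has $(s,t)$ of size $T=B/H$. The variance leads to the lattice of sextic forms vanishing at two such pairs, and once $B>H^4$ its shortest vectors are longer than the box in which $g$ lies. Thus we cannot count lattice points. We instead expand the indicator function of the squares in additive characters, having subtracted a major arc model of the kind used in \cite{gmpp}. Each $(s,t)$ then determines a closed geodesic in the torus $(\RR/\ZZ)^7$ dual to the space of sextics, and the variance is governed by the places where two geodesics pass close to one another. We show in \S\ref{s:expsum} that such encounters are rare, while the average over $f$ supplies square-root cancellation in the sum over $x$.

This argument does not see the points for which $k=\gcd(s,t)$ is large. They satisfy $y^2\equiv x^3\bmod k^4$, and we control them by the estimates that Baier and Browning devised for the $\mathbf E_7$ surface. Both parts of the proof reach their limit at $B=H^5$. Finally, in order to recognise Peyre's constant, we must deal with bad primes far larger than $H$ and with an Artin $L$-function of degree $8$. Here, and only here, we use the zero-free half-plane recently established by Liu \cite{liu}, following OpenAI \cite{openai}.

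\section{Technical preliminaries}\label{s:prelim}

We write $\s=(s,t)$ and $\e(\theta)=\exp(2\pi i\theta)$. We use $|\cdot|$ for the supremum norm and $\|\cdot\|$ for the distance, in this norm, to the nearest integer vector. Set
$$
T:=B/H,\qquad \Lambda:=B/H^2=T^2/B,\qquad z:=H^{\delta_1},\qquad \Delta:=H^{\delta_2}.
$$
Here $\delta_1>0$ is a small absolute constant, $\delta_2>0$ is small in terms of $\delta_1$ and $\ve$, and $H$ is large. The notation $U\prec V$ means that $U\ll\Delta^CV$ for an absolute constant $C$. In particular it absorbs factors $H^{o(1)}$. Implied constants may depend on the small parameters, except when they occur in an exponent.

\subsection{Averages over the coefficients}

Fix a smooth function $\omega\ge0$, supported in $[-2,2]$ and equal to $1$ on $[-1,1]$. Choose the coefficients $f_i,g_i\in\ZZ$ independently, with probabilities proportional to $\omega(f_i/H^4)$ and $\omega(g_i/H^6)$. The symbols $\Prob$ and $\EE$ refer to this choice. An event of probability $\eta$ occupies a proportion $O(\eta)$ of $\mathcal F(H)$. Poisson summation gives
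\begin{equation}\label{eq:poisson}
\EE\,\e(\boldsymbol\theta\cdot\mathbf f)\ll_A(1+H^4\|\boldsymbol\theta\|)^{-A},\qquad
\EE\,\e(\boldsymbol\theta\cdot\mathbf g)\ll_A(1+H^6\|\boldsymbol\theta\|)^{-A},
\end{equation}
where $\mathbf f,\mathbf g$ are the coefficient vectors. Put $\vv_j(\s):=(s^j,s^{j-1}t,\dots,t^j)$, so that $f(\s)=\mathbf f\cdot\vv_4(\s)$ and $g(\s)=\mathbf g\cdot\vv_6(\s)$.

\begin{lemma}\label{lem:line}
Let $\uu\in\ZZ^2$ be primitive, let $1\le j\le6$ and let $\eta>0$.
\begin{itemize}
\item[(i)] If $\|\beta\vv_j(\uu)\|\le\eta<1/(2|\uu|)$ then $\|\beta\|\le\eta|\uu|^{-j}$.
\item[(ii)] We have $\meas\{\beta\in\RR/\ZZ:\|\beta\vv_j(\uu)\|\le\eta\}\ll\eta|\uu|^{-j}(1+\eta|\uu|)^j$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $|\beta\vv_j(\uu)-\mathbf k|\le\eta$ with $\mathbf k\in\ZZ^{j+1}$. The $j$ integers $w_i=u_2k_i-u_1k_{i+1}$ satisfy $|w_i|\le2\eta|\uu|$, and they determine $\mathbf k$ modulo $\ZZ\vv_j(\uu)$. Given the $w_i$, therefore, $\beta$ lies in an interval of length $2\eta|\uu|^{-j}$ modulo $1$. This proves (ii). In case (i) the $w_i$ vanish, so that $\mathbf k\in\ZZ\vv_j(\uu)$.
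\end{proof}

We detect an equation $f(\uu)=a$ or $g(\uu)=b$ by an integral over $\RR/\ZZ$, apply \eqref{eq:poisson}, and use part (ii) for dyadic values of $\eta$. For primitive $\uu$ and any $a,b\in\ZZ$ this yields
\begin{equation}\label{eq:anti}
\begin{aligned}
\Prob(f(\uu)=a)&\ll(H|\uu|)^{-4}&&\text{if }|\uu|\ll H^4,\\
\Prob(g(\uu)=b)&\ll(H|\uu|)^{-6}&&\text{if }|\uu|\ll H^6.
\end{aligned}
\end{equation}

\subsection{Cubic congruences}

The following result is the case $a=b=1$ of \cite[Theorems 1.2 and 8.1]{bb}, for a square modulus.

\begin{lemma}\label{lem:bb}
Let $q$ be a square, let $U,V\ge1$ and let $\eta>0$. Consider the integers $x,y$ such that $0<y\le U$, $|x|\le V$, $(xy,q)=1$ and $y^2\equiv x^3\bmod q$.
\begin{itemize}
\item[(i)] Their number is
$$
\ll_\eta(qUV)^\eta\left(\frac{UV}q+\frac{U+U^{1/2}V^{3/4}}{q^{1/2}}+\frac{q^{1/2}V}U+\frac{q^{1/2}}{V^{1/2}}\right).
$$
\item[(ii)] Let $W\ge16$ satisfy $qW\le\min\{U^2,V^3\}$ and $\log(2qUV)\ll\log W$, and put $\Omega:=U/(qW)^{1/2}$. The number of them with $|y^2-x^3|\le qW$ is
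$$
\ll_\eta W^\eta\left(\frac{W^{5/6}}{q^{1/6}}+W^{1/2}+q^{1/8}W^{1/4}\Omega^{1/2}+\frac{q^{1/3}}{W^{1/6}}+q^{1/12}W^{1/3}\Omega^{2/3}\right).
$$
\end{itemize}
\end{lemma}

\section{Removal of the atypical points}\label{s:first}

By a \emph{solution} we mean a vector $(\s,x,y)\in\ZZ^4$ with $y^2=F(\s,x)$, $\s\ne\mathbf0$, $\gcd(s,t,x)=1$ and $h\le B$. There are $2N_X(B)-2$ of them. Write $\s=k\uu$ with $k\ge1$ and $\uu$ primitive. Then $(k,x)=1$ and
\begin{equation}\label{eq:fibre}
y^2=x^3+k^4ax+k^6b,\qquad a=f(\uu),\quad b=g(\uu).
\end{equation}
Let $\mathcal N(K,R,Y)$ be the expected number of solutions for which
$$
k,\qquad H|\uu|,\qquad\max\{kH|\uu|,|x|^{1/2}\}
$$
lie in the dyadic ranges beginning at $K,R,Y$, and put $Z:=\min\{B,Y\}$. There are $O(\log^3H)$ triples to consider, and in each of them
$$
R\gg H,\quad KR\ll Y,\quad K\ll Z,\quad a\ll R^4,\quad b\ll R^6,\quad x\ll Z^2,\quad y\ll Y^3.
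$$

\begin{lemma}\label{lem:first}
Let $1\le B\le H^5$. Then
\begin{equation}\label{eq:first1}
\mathcal N(K,R,Y)\ll\frac{\log2K}{H^2}\left(\frac{KZ^2}{R^4}+\frac{KR^2Z^2}{Y^3}\right).
\end{equation}
If $R\le H^5$ then we also have
\begin{equation}\label{eq:first2}
\mathcal N(K,R,Y)\ll\frac{H^{o(1)}}{H^2}\left(\frac{Z^2}{R^5}+\frac{RZ^2}{Y^2}\right).
\end{equation}
\end{lemma}

\begin{proof}
There are $O(R^2/H^2)$ choices for $\uu$. For a large constant $C_0$ we distinguish Case I, in which $Y\le C_0KR$, from Case II, in which $Y>C_0KR$. In Case II we have $x\asymp Y^2$, $y^2\asymp Y^6$ and $Z\asymp Y$.

Fix $k,\uu,x$ and $f$. By \eqref{eq:fibre} the integer $y$ lies in $O(\tau(k))$ classes modulo $k^6$. In both cases it also lies in two intervals of length $O((KR)^6/Y^3)$. This leaves $O(\tau(k)(1+R^6/Y^3))$ values. Each determines $b$ and so occurs with probability $O(R^{-6})$, by \eqref{eq:anti}. This gives \eqref{eq:first1}.

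For \eqref{eq:first2} we claim that, for given $k$, the number of possible pairs $(x,y)$ is
\begin{equation}\label{eq:pairs}
\ll H^{o(1)}Z^2R^3/K.
\end{equation}
One can have $y=0$ only when $k=1$, and the $O(Z^2)$ such pairs are acceptable. In Case I we apply Lemma \ref{lem:bb}(i) with $q=k^4$, $U\asymp(KR)^3$ and $V\asymp Z^2$. The bracket is $O(Z^2R^3/K+KR^3)$, which suffices since $K\ll Z$. In Case II we apply Lemma \ref{lem:bb}(ii) with
$$
q=k^4,\quad U\asymp Y^3,\quad V\asymp Y^2,\quad W\asymp Y^2R^4,\quad\Omega\asymp(Y/KR)^2.
$$
The bracket is now
$$
\ll\frac{Y^{5/3}R^{10/3}}{K^{2/3}}+YR^2+\frac{Y^{3/2}}{K^{1/2}}+\frac{K^{4/3}}{Y^{1/3}}+\frac{Y^2}K\ll\frac{Y^2R^3}K,
$$
since $KR\ll Y$. This proves \eqref{eq:pairs}.

Given $k,x,y$, equation \eqref{eq:fibre} fixes $ax+k^2b$. Hence $a$ is determined modulo $k^2$ and $b$ is determined modulo $x$. Using the first fact in Case I and the second in Case II, we find $O(1+R^6/Y^2)$ pairs $(a,b)$. Each has probability $O(R^{-10})$ by \eqref{eq:anti}, and \eqref{eq:first2} follows on summing over $k$ and $\uu$.
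\end{proof}

The second terms in these two bounds satisfy
\begin{equation}\label{eq:second}
\frac{KR^2Z^2}{Y^3}=\frac{KR}Y\cdot\frac{RZ^2}{Y^2},\qquad
\frac{RZ^2}{Y^2}\ll\frac BK\min\left\{\frac{KR}B,\frac B{KR}\right\}.
\end{equation}
For $B=H^{2-\ve}$ we deduce from \eqref{eq:first2} that $\EE(N_X(B)-1)\ll H^{o(1)-\ve}$. This justifies the remark after Theorem \ref{main}.

From now on we suppose that $H^2\le B\le H^{5-\ve}$. Let
$$
\mathcal S:=\{\s\in\ZZ^2:\ T/\Delta\le|\s|\le\Delta T,\ \gcd(s,t)\le\Delta\}.
$$
If $\s=k\uu\in\mathcal S$ then $T/\Delta^2\le|\uu|\le H^{4-\ve/2}$. Fix a smooth function $\psi:\RR\to[0,1]$, supported in $[\Delta^{-30},1]$ and equal to $1$ on $[2\Delta^{-30},1-\Delta^{-30}]$, with $\psi^{(j)}\ll_j\Delta^{30j}$. Define
$$
\nu(n):=\psi(n/B^6)\#\{y\in\ZZ:y^2=n\},\qquad
N^\flat:=\sum_{\s\in\mathcal S}\sum_x\nu(F(\s,x)).
$$
Here and below, sums over $x$ are restricted by $|x|\le B^2$ and $\gcd(s,t,x)=1$.

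\begin{lemma}\label{lem:tail}
We have $\EE N^\flat\ll\Lambda$. Moreover $2N_X(B)-2-N^\flat$ is non-negative and has mean $O(\Lambda\Delta^{-1/2})$.
\end{lemma}

\begin{proof}
For $\s\in\mathcal S$ we use \eqref{eq:first1}. Here $KZ^2/R^4\prec B^{-2}$, which is negligible. By \eqref{eq:second} the other term sums geometrically over $Y$, then $R$, then $K$, giving $O(\Lambda)$.

If $\s\notin\mathcal S$ then the last expression in \eqref{eq:second} is $O(B/\Delta)$. For $R\le H^5$ we use \eqref{eq:first2}, with $Z^2/R^5\ll BH^{-\ve}$. For $R>H^5$ we use \eqref{eq:first1}, with $KZ^2/R^4\ll BH^{-10}$. The total is $O(H^{o(1)}\Lambda/\Delta)$.

Finally, if $\s\in\mathcal S$ and $\psi(y^2/B^6)\ne1$ then $y$ takes one of $O(\Delta^{-15}B^3)$ values. By \eqref{eq:anti} the expected number of these solutions is
$$
\ll\Delta^2T^2\cdot B^2\cdot\Delta^{-15}B^3\cdot(B/\Delta^2)^{-6}=\Lambda/\Delta.\qedhere
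$$
\end{proof}

\section{Exponential sums}\label{s:expsum}

We measure the distance of $\alpha\in\RR/\ZZ$ from the rationals by
$$
\q(\alpha):=\min_{q\ge1}\big(q+B^6\|q\alpha\|\big).
$$
Dirichlet's theorem gives $\q(\alpha)\ll B^3$, and plainly
\begin{equation}\label{eq:arcs}
\meas\{\alpha:\q(\alpha)\le P\}\ll P^2/B^6.
\end{equation}

Let $G(c,q):=\sum_{y\bmod q}\e(cy^2/q)$ and
$$
r_q(n):=\frac1q\sum_{\substack{c\bmod q\\(c,q)=1}}G(c,q)\,\e(-cn/q).
$$
This is real and multiplicative in $q$, and $\sum_{i\le j}r_{p^i}(n)$ is the number of square roots of $n$ modulo $p^j$. Our model for $\nu$ is
$$
\nu_0(n):=\psi(n/B^6)\,n^{-1/2}\sum_{q\ge1}\omega(q/z)r_q(n).
$$
Set $\varrho:=\nu-\nu_0$ and $\hat\varrho(\alpha):=\sum_n\varrho(n)\e(\alpha n)$, and define $\hat\nu,\hat\nu_0$ likewise.

\begin{lemma}\label{lem:squares}
We have $\hat\varrho(\alpha)\prec B^3\q(\alpha)^{-1/2}$. If $\q(\alpha)\le z$ then $\hat\varrho(\alpha)\ll B^{-100}$.
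\end{lemma}

\begin{proof}
The bound $\hat\nu(\alpha)\prec B^3\q(\alpha)^{-1/2}$ follows by partial summation from Weyl's inequality, in the form
$$
\sum_{y\le Y}\e(\alpha y^2)\ll Y^{1+o(1)}\big(P^{-1}+Y^{-1}+PY^{-2}\big)^{1/2},
$$
where $P=q+Y^2|q\alpha-c|$ and $(c,q)=1$ (see \cite[Lemma 2.4 and \S2.8, Exercise 2]{vaughan}). Next,
$$
\hat\nu_0(\alpha)=\sum_q\omega(q/z)\sum_{\substack{c\bmod q\\(c,q)=1}}\frac{G(c,q)}q\sum_n\frac{\psi(n/B^6)}{n^{1/2}}\e\big(n(\alpha-c/q)\big).
$$
The inner sum is $O_A(\Delta^{15}B^3(1+\Delta^{-30}B^6\|\alpha-c/q\|)^{-A})$. Thus only the fraction nearest to $\alpha$ matters, and the bound for $\hat\nu_0$ follows from $G(c,q)\ll q^{1/2}$.

If $\q(\alpha)\le z$ then $\alpha=c/q+\beta$ with $q\le z$ and $|\beta|\le z/B^6$. Poisson summation then shows that each of $\hat\nu(\alpha)$ and $\hat\nu_0(\alpha)$ equals
$$
\frac{G(c,q)}q\int_{-\infty}^\infty\psi(y^2/B^6)\e(\beta y^2)\dif y+O(B^{-100}).\qedhere
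$$
\end{proof}

For $\s=k\uu\in\mathcal S$ we define the cubic Weyl sum
$$
V_\s(\alpha):=\sum_x\e\big(-\alpha(x^3+f(\s)x)\big).
$$

\begin{lemma}\label{lem:cubes}
We have $\EE|V_\s(\alpha)|^2\prec B^2+B^4/\q(\alpha)$.
\end{lemma}

\begin{proof}
Expanding the square and using \eqref{eq:poisson}, we get $\EE|V_\s(\alpha)|^2\ll B^2(1+n)$, where $n$ counts the integers $1\le l\le2B^2$ with $\|\alpha lk^4\vv_4(\uu)\|\le\Delta/H^4$. By Lemma \ref{lem:line}(i), for each such $l$ there is an integer $m$ with
$$
|\alpha lk^4-m|\le\Delta^9B^{-4}.
$$
The determinant of any two of the vectors $(lk^4,m)$ is $O(\Delta^{13}B^{-2})$ and so vanishes. Hence they are distinct positive multiples of one primitive vector $(q,c)$. If $n\ge1$, the largest of them shows that $q\prec B^2/n$ and $|q\alpha-c|\prec B^{-4}/n$. Thus $\q(\alpha)\prec B^2/n$, as required.
\end{proof}

The encounters mentioned in \S\ref{s:intro} will be counted by
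$$
D_\s(\alpha):=\#\{1\le d\le N:\|\alpha d\vv_5(\s)\|\le\eta\},\qquad N:=2\Delta^2T^2,\quad\eta:=2\Delta^2T/H^6.
$$

\begin{lemma}\label{lem:meet}
Let $\s\in\mathcal S$. If $\q(\alpha)>z$ then $D_\s(\alpha)\prec T^2z^{-1/2}$. Moreover
$$
\int_0^1D_\s(\alpha)\dif\alpha\prec\frac{T^2}{B^2H^2}.
$$
\end{lemma}

\begin{proof}
The first part is Vinogradov's argument. Write $D_\s(\alpha)=\theta N$. We may assume that $\theta\ge1/z$, so that $\theta N$ is large and $\eta=o(\theta)$. Two of the integers counted differ by some $r$ with $1\le r\ll1/\theta$, and then
$$
\lambda:=\|\alpha r\vv_5(\s)\|\le2\eta.
$$
Suppose that $\lambda>0$ and consider a coordinate at which it is attained. As $d$ runs through a class modulo $r$, this coordinate of $\alpha d\vv_5(\s)$ moves around $\RR/\ZZ$ in steps of length $\lambda$. Therefore
$$
\theta N\ll r(1+\eta/\lambda)(1+\lambda N/r)\ll r\eta/\lambda+\eta N.
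$$
It follows that $\lambda\ll\eta/(\theta^2N)$, and this is also true if $\lambda=0$. In particular $\lambda<1/(2|\uu|)$, so that Lemma \ref{lem:line}(i) gives
$$
\|rk^5\alpha\|\le\lambda|\uu|^{-5}\prec\theta^{-2}B^{-6}.
$$
Hence $z<\q(\alpha)\prec\theta^{-2}$, which is the first claim.

Multiplication by $dk^5$ preserves measure on $\RR/\ZZ$. By Lemma \ref{lem:line}(ii) the integral is therefore
$$
\prec T^2\left(\frac\eta{T^5}+\eta^6\right)\prec\frac{T^2}{B^2}\left(\frac1{H^4T^2}+\frac{T^8}{H^{34}}\right).
$$
This suffices, since $T\le H^4$.
\end{proof}

\section{Estimation of the variance}\label{s:var}

We are ready to compare $N^\flat$ with
$$
\mathcal M:=\sum_{\s\in\mathcal S}\sum_x\nu_0(F(\s,x)).
$$

\begin{thm}\label{t:var}
We have $\EE(N^\flat-\mathcal M)^2\ll\Lambda+\Lambda^2z^{-1/4}$.
\end{thm}

To prove this we write $N^\flat-\mathcal M=\sum_{\s\in\mathcal S}E_\s$, where
$$
E_\s:=\sum_x\varrho(F(\s,x))=\int_0^1\hat\varrho(\alpha)V_\s(\alpha)\e(-\alpha g(\s))\dif\alpha.
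$$
Let $\Sigma_0$ and $\Sigma_1$ be the sums of $\EE(E_\s E_{\s'})$ over the pairs for which $d=st'-s't$ is zero and non-zero, respectively.

\subsection{Treatment of $\Sigma_1$}

We average over $g$ first. By \eqref{eq:poisson}, up to a negligible error, only those $\alpha,\alpha'$ contribute for which
\begin{equation}\label{eq:close}
\|\alpha\vv_6(\s)-\alpha'\vv_6(\s')\|\le\Delta/H^6.
\end{equation}
This condition is symmetric in $(\s,\alpha)$ and $(\s',\alpha')$. The inequality $2|ww'|\le|w|^2+|w'|^2$ therefore gives
$$
\Sigma_1\ll1+\sum_{\s\in\mathcal S}\int_0^1|\hat\varrho(\alpha)|^2\,\EE|V_\s(\alpha)|^2\sum_{\substack{\s'\in\mathcal S\\ d\ne0}}\meas\{\alpha':\text{\eqref{eq:close} holds}\}\dif\alpha.
$$
The measure is $\prec B^{-6}$, by Lemma \ref{lem:line}(ii) applied to the difference of two admissible $\alpha'$.

Let $\boldsymbol\theta$ be the vector in \eqref{eq:close}. The combinations $t'\theta_i-s'\theta_{i+1}$ do not involve $\alpha'$, and they are the coordinates of $\alpha d\vv_5(\s)$. Thus \eqref{eq:close} implies that $\|\alpha d\vv_5(\s)\|\le\eta$. Moreover $|d|\le N$, and each $d$ arises from $O(\Delta^3)$ vectors $\s'$. Lemmas \ref{lem:squares} and \ref{lem:cubes} now yield
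$$
\Sigma_1\ll1+\Delta^{O(1)}T^2\max_{\s\in\mathcal S}\int_{\q(\alpha)>z}\left(\frac{B^4}{\q(\alpha)^2}+\frac{B^2}{\q(\alpha)}\right)D_\s(\alpha)\dif\alpha.
$$
Over $\q(\alpha)\le B^2$ the bracket has integral $O(B^{-2}\log B)$, by \eqref{eq:arcs}, and we use the first part of Lemma \ref{lem:meet}. For $\q(\alpha)>B^2$ the bracket is bounded and we use the second part. Since $T^4/B^2=\Lambda^2$ we conclude that
$$
\Sigma_1\ll1+\Delta^{O(1)}\Lambda^2(z^{-1/2}+H^{-2}),
$$
which is satisfactory.

\subsection{Treatment of $\Sigma_0$}

For a primitive vector $\uu$, taken up to sign, let $n_\uu$ and $m_\uu$ be the contributions to $N^\flat$ and $\mathcal M$ from $\s\in\ZZ\uu$. There are $\prec T^2$ relevant $\uu$, and
$$
\Sigma_0=\sum_\uu\EE(n_\uu-m_\uu)^2\le2\sum_\uu\EE(n_\uu^2+m_\uu^2).
$$
Trivially $m_\uu\prec z^2/B$, so that these terms contribute $\prec z^4H^{-2}$.

The quantity $n_\uu^2$ counts, with weights at most $1$, pairs of triples $(k,x,y)$ and $(k',x',y')$ satisfying \eqref{eq:fibre}, where $0<|k|,|k'|\le\Delta$. Put $l=k'^2x-k^2x'$. If $l=0$ then the triples agree up to the signs of $k$ and $y$. Such pairs contribute at most $4\EE N^\flat\ll\Lambda$, by Lemma \ref{lem:tail}.

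If $l\ne0$ then the two equations determine $a$ and $b$. On eliminating $b$ we also find that
$$
l\mid(k'^3y)^2-(k^3y')^2.
$$
When the right-hand side is non-zero we choose $k,k',y,y',x$ and use the divisor bound, obtaining $\prec B^8$ pairs. When it vanishes there are $\prec B^7$ pairs. Each pair occurs with probability $\prec B^{-10}$, by \eqref{eq:anti}. Summing over $\uu$ gives a contribution $\prec T^2B^{-2}=H^{-2}$. As $\Lambda\ge1$, we have shown that $\Sigma_0\ll\Lambda$. This completes the proof of Theorem \ref{t:var}.

\section{Asymptotic formula for $\mathcal M$}\label{s:local}

\subsection{Regular surfaces}

Fix a non-zero integer polynomial $\mathfrak d$ in the coefficients of $f$ and $g$, divisible by $6$, such that $X$ is smooth over every field in which $\mathfrak d(f,g)\ne0$. Call a prime $p$ \emph{degenerate} if $p\le3$, or if the reduction of $X$ has a singularity other than an ordinary double point. Let $e_p$ be the largest $e$ for which $y^2-F$ and its four partial derivatives have a common zero modulo $p^e$ with $p\nmid\s$. This is finite when $X$ is smooth. Put
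$$
\mathfrak m:=\prod_{p\text{ degenerate}}p^{e_p}.
$$
Let $0<\kappa\le1/2$. We say that $X$ is \emph{$\kappa$-regular} if $\mathfrak d(f,g)\ne0$, the Galois group acts through the whole of $W(\mathbf E_8)$, and
$$
|\mathfrak d(f/H^4,g/H^6)|\ge H^{-\kappa},\qquad\mathfrak m\le H^\kappa.
$$

\begin{lemma}\label{lem:regular}
The probability that $X$ is not $\kappa$-regular is $O(H^{-c\kappa})$, for an absolute constant $c>0$.
\end{lemma}

\begin{proof}
The conditions on $\mathfrak d$ are covered by the usual bounds for the zeros and the sublevel sets of a fixed polynomial. The generic Galois group is $W(\mathbf E_8)$ (see \cite{vz}), so the surfaces with a smaller group form a thin set. The large sieve \cite[Chapter 13]{serre}, applied in cubes of side $H^4$, shows that this set has probability $O(H^{-1})$.

It remains to treat $\mathfrak m$. A common zero modulo $p^e$ has $2y\equiv0$, so up to scaling there are $O(p^{2e})$ candidates. After moving $\s$ to $(1,0)$ we see that each candidate determines the three coefficients $f_0,g_0,g_1$. Hence the condition $e_p\ge e$ has density $O(p^{-e})$. For $p\ge5$, the singularity fails to be ordinary precisely when $f_1^2=12x(f_2x+g_2)$, which is one further condition. Thus degeneracy has density $O(p^{-2})$, and it confines $(f,g)$ to a fixed subscheme of codimension $2$.

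By the geometric sieve \cite[Lemma 2.1]{bhb}, two fixed coprime polynomials in the coefficients have a common prime factor exceeding $P$ with probability $O((P^{-1}+H^{-4})\log H)$. We may therefore assume that no degenerate prime exceeds $H^\kappa$. If $\mathfrak m>H^\kappa$ it then has a divisor $m\in(H^\kappa,H^{2\kappa}]$. For such $m$ the Chinese remainder theorem gives
$$
\Prob(m\mid\mathfrak m)\ll\prod_{p^e\|m}Cp^{-\max\{2,e\}},
$$
with $C$ absolute. The right-hand side remains summable after multiplication by $m^{1/4}$, so the total is $O(H^{-\kappa/4})$.
\end{proof}

\subsection{The singular series}

Let $A(q)$ be the mean value of $r_q(F(\uu,x))$ over all $x\bmod q$ and all primitive $\uu\bmod q$. It is multiplicative, and we put
$$
\mathcal D_k(w):=\sum_{(q,k)=1}A(q)q^{-w}.
$$
If $p\mid\s$ then the reduction of $y^2=F(\s,x)$ is $y^2=x^3$. This curve has $p-1$ points with $x\ne0$, all of them smooth. By Hensel's lemma $r_{p^j}(F(\s,x))$ then has mean zero over the units $x$ for each $j\ge1$, and
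\begin{equation}\label{eq:sigma}
\sigma_p=\Big(1-\frac1{p^2}\Big)\sum_{j\ge0}A(p^j)+\frac1{p^2}\Big(1-\frac1p\Big).
\end{equation}

\begin{lemma}\label{lem:series}
Let $X$ be $\kappa$-regular and let $\mathfrak S:=\prod_p\sigma_p$. Then $H^{-O(\kappa)}\ll\mathfrak S\ll H^{O(\kappa)}$ and
$$
\frac1{\zeta(2)}\sum_{k\le\Delta}\frac{\varphi(k)}{k^3}\sum_{(q,k)=1}\omega(q/z)A(q)=\mathfrak S+O\big(H^{O(\kappa)}\Delta^{-1/2}\big).
$$
\end{lemma}

\begin{proof}
Let $\rho$ be the Galois representation on the orthogonal complement of the canonical class. It has dimension $8$ and no invariant vectors. For $p\nmid\mathfrak d(f,g)$ we have $\#X(\mathbb F_p)=p^2+(1+t_p)p+1$, where $t_p$ is the trace of Frobenius on $\rho$. Hence
$$
A(p)=\frac{\#X(\mathbb F_p)-1}{p(p+1)}-1=\frac{t_p}{p+1},\qquad A(p^j)=0\quad(j\ge2).
$$

Suppose next that $p\mid\mathfrak d(f,g)$ but that $p$ is not degenerate. We claim that $A(p^j)\ll p^{-j/2}$. For $j=1$ this follows from Hasse's bound on each fibre. For $j\ge2$ we scale so that $s=1$ or $t=1$, and note that only the residue discs of the $O(1)$ singular points contribute. On such a disc the Morse lemma turns $y^2-F$ into a constant plus a unimodular ternary quadratic form. The integral of $\e(c(y^2-F)/p^j)$ over the disc is therefore $O(p^{-3j/2})$, and the claim follows on summing over $c$.

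Finally, for degenerate $p$ we have $|A(p^j)|\le p^j$, and $A(p^j)=0$ for $j>2e_p+1$ by Hensel's lemma. Since $\mathfrak d(f,g)\ll H^{O(1)}$, these estimates show that
$$
\mathcal D_k(w)=L(1+w,\rho)\,\mathcal U_k(w),
$$
where the Euler product $\mathcal U_k$ converges absolutely for $\Re w\ge-1/4$ and is $O(\mathfrak m^{O(1)}(kH)^{o(1)})$ there.

Liu \cite{liu} has shown that there is an absolute constant $\beta_0<1$ such that no Hecke $L$-function of finite order, over any number field, vanishes in $\Re w>\beta_0$. The splitting field of $\rho$ has bounded degree and discriminant $H^{O(1)}$. By Brauer induction, the Borel--Carath\'eodory theorem and Hadamard's three circles theorem, $L(1+w,\rho)$ is holomorphic and non-zero for $\Re w\ge-c_1$, where $c_1=\min\{1/4,(1-\beta_0)/2\}$, and it satisfies
$$
L(1+w,\rho)^{\pm1}\ll\big(H(2+|w|)\big)^{o(1)}.
$$
Thus $\mathcal D_k(0)\ll H^{O(\kappa)}k^{1/4}$, and Mellin inversion gives
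$$
\sum_{(q,k)=1}\omega(q/z)A(q)=\mathcal D_k(0)+O\big(H^{O(\kappa)}k^{1/4}z^{-c_1}\big).
$$
Comparing Euler factors with \eqref{eq:sigma}, we see that
$$
\frac1{\zeta(2)}\sum_{k\ge1}\frac{\varphi(k)}{k^3}\mathcal D_k(0)=\mathfrak S.
$$
Since $z^{c_1}\ge\Delta$, this proves the asymptotic formula and the upper bound for $\mathfrak S$. The lower bound follows from that for $L(1,\rho)$ and from the local estimates above, on using $\sigma_p\ge1/(2p^2)$ at the degenerate primes and at the primes of bounded size.
\end{proof}

\subsection{The singular integral}

Let
$$
\mathcal J:=\int_{T/\Delta\le|\s|\le\Delta T}\int_{|x|\le B^2}\psi(F/B^6)F^{-1/2}\dif x\dif\s.
$$

\begin{lemma}\label{lem:integral}
If $X$ is $\kappa$-regular then $\Lambda\ll\sigma_\infty B\ll H^{O(\kappa)}\Lambda$ and
$$
\mathcal J=2\sigma_\infty B+O\big(H^{O(\kappa)}\Delta^{-1/10}\Lambda\big).
$$
\end{lemma}

\begin{proof}
The lower bound comes from the part of \eqref{eq:peyre} in which $1/2\le x\le3/4$ and $H|\s|$ is smaller than a suitable constant.

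Let $\Gamma$ be the surface $\max\{|\tilde\s|,|\tilde x|^{1/2}\}=1$ in $\RR^3$, and let $\tilde F$ be the polynomial formed from $f/H^4$ and $g/H^6$. If $\tilde F$ and its gradient vanish at a point of $\Gamma$ then $\mathfrak d(f/H^4,g/H^6)=0$. The \L ojasiewicz inequality, applied jointly in the point and the coefficients, therefore gives $|\tilde F|+|\nabla\tilde F|\gg H^{-O(\kappa)}$ on $\Gamma$. By Euler's identity the same is true of the tangential gradient. Hence
\begin{equation}\label{eq:sublevel}
\meas\{\gamma\in\Gamma:|\tilde F(\gamma)|\le\lambda\}\ll H^{O(\kappa)}\lambda,\qquad\int_\Gamma|\tilde F|^{-5/6}\ll H^{O(\kappa)}.
\end{equation}

By homogeneity, $2\sigma_\infty B$ is the integral of $F^{-1/2}$ over $|\s|\le B$, $|x|\le B^2$ and $0<F\le B^6$. We substitute
$$
(H\s,x)=(r\tilde\s,r^2\tilde x),\qquad r=\vartheta B\tilde F^{-1/6},
$$
with $(\tilde\s,\tilde x)\in\Gamma$ and $0<\vartheta\le1$. Up to a bounded factor, the measure $F^{-1/2}\dif\s\dif x$ becomes $\Lambda\tilde F^{-2/3}\dif\vartheta\dif\gamma$. The upper bound for $\sigma_\infty B$ follows from \eqref{eq:sublevel}.

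At a point which does not receive full weight in $\mathcal J$, one of $\vartheta$, $1-\vartheta$, $|\tilde\s|$ and $\tilde F$ is $O(\Delta^{-1/2})$. These points form a set of measure $O(H^{O(\kappa)}\Delta^{-1/2})$ in $\Gamma\times(0,1]$. H\"older's inequality with exponents $5/4$ and $5$ completes the proof.
\end{proof}

\subsection{Conclusion}

In $\mathcal M$ we write $\s=k\uu$. The mean value of $\mathbf1_{(x,k)=1}r_q(F(k\uu,x))$ over $x$ vanishes if $(q,k)>1$, by the remark preceding \eqref{eq:sigma}. If $(q,k)=1$ then, on scaling $x$ by $k^2$ and averaging over primitive $\uu\bmod q$, we obtain $A(q)\varphi(k)/k$.

The weight $\psi(F/B^6)F^{-1/2}$ is $\prec B^{-3}$. Its derivatives in $\s$ are $\prec B^{-3}T^{-1}$, and its derivative in $x$ is $\prec B^{-5}$. We split $x$ and the primitive vectors $\uu$ into classes modulo $kq$ and replace the sums by integrals, getting
$$
\mathcal M=\frac{\mathcal J}{\zeta(2)}\sum_{k\le\Delta}\frac{\varphi(k)}{k^3}\sum_{(q,k)=1}\omega(q/z)A(q)+O\left(\frac{(\Delta z)^{O(1)}\Lambda}T\right).
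$$
Since $T\ge H$, Lemmas \ref{lem:series} and \ref{lem:integral} now give the following result.

\begin{lemma}\label{lem:main}
If $X$ is $\kappa$-regular then $\mathcal M=2c_XB+O(H^{O(\kappa)}\Delta^{-1/10}\Lambda)$.
\end{lemma}

\section{Proof of Theorems \ref{main} and \ref{t:root}}

\subsection{A single height}

Choose $\kappa>0$ so small that the error in Lemma \ref{lem:main} is $O(\Lambda\Delta^{-1/20})$, and let $\delta>0$ be small in terms of $\kappa$ and $\delta_2$. By Lemmas \ref{lem:tail} and \ref{lem:regular} and Markov's inequality, we have
$$
\big|2N_X(B)-2c_XB-(N^\flat-\mathcal M)\big|\le2+H^{-\delta}\Lambda
$$
outside an event of probability $O(H^{-\delta})$. By Theorem \ref{t:var} and Chebyshev's inequality,
$$
\Prob\big(|N^\flat-\mathcal M|>\xi\Lambda^{1/2}+H^{-\delta}\Lambda\big)\ll\xi^{-2}+H^{2\delta}z^{-1/4}\ll\xi^{-2}+H^{-\delta}.
$$
We may assume that $\xi\ge2$, so that $2\le\xi\Lambda^{1/2}$. This proves Theorem \ref{t:root}.

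\subsection{Final deduction of Theorem \ref{main}}

Let $\delta$ be as in Theorem \ref{t:root}. We may suppose that $\delta\le\ve/4$, and we take $\xi=H^{\ve/4}$. For each $B\in[H^{2+\ve},H^{5-\ve}]$ we then have
\begin{equation}\label{eq:net}
|N_X(B)-c_XB|\le2BH^{-2-\delta},
\end{equation}
apart from a proportion $O(H^{-\delta})$ of the surfaces.

Choose $O(H^{\delta/2}\log H)$ values of $B$ in this interval, including the endpoints, such that consecutive ratios are at most $1+H^{-\delta/2}$. Then \eqref{eq:net} holds for all of them at once, apart from a proportion $O(H^{-\delta/3})$. Since $N_X(B)$ is non-decreasing, the remaining surfaces satisfy
$$
N_X(B)=c_XB\big(1+O(H^{-\delta/2})\big)+O(BH^{-2-\delta})
$$
throughout the interval.

Finally, if $\kappa$ is small enough in terms of $\delta$, Lemmas \ref{lem:series} and \ref{lem:integral} show that $c_X\gg H^{-2-\delta/2}$ for every $\kappa$-regular $X$. Such a surface is smooth of Picard rank $1$, and the irregular surfaces are accounted for by Lemma \ref{lem:regular}. Theorem \ref{main} follows on reducing $\delta$.

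\end{document}
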